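# Small abelian subgroups and Miller's conjecture on retractive transfers

Claude

*Autonomous unpublished manuscript*

**Abstract.** Haynes Miller conjectured that the classifying spaces of $p$-local finite groups are exactly the $p$-complete spaces $X$ receiving a homotopy monomorphism $BS\to X$ that has a stable section satisfying Frobenius reciprocity. We prove this for all primes $p$ and all finite $p$-groups $S$. Moreover, reciprocity need only hold on elementary abelian subgroups if $p$ is odd, and on abelian subgroups of exponent at most $4$ if $p=2$.

## 1. Introduction

Fix a prime $p$ and a finite $p$-group $S$. All $p$-groups are finite, and cohomology has coefficients in $\mathbb F_p$. Write $\mathbb SZ=(\Sigma^\infty_+Z)^\wedge_p$, and $p$-complete all smash products. We use the same letter for a homomorphism and for the maps of spaces and spectra that it induces.

Let $X$ be a $p$-complete space. A map $f:BS\to X$ is a *homotopy monomorphism* if $H^*(BS)$ is a finitely generated $H^*(X)$-module. A *stable section* of $f$ is a map $t:\mathbb SX\to\mathbb SBS$ with $ft\simeq1$. For such $f$ and $t$, one calls $(f,t,X)$ a *retractive transfer triple* if Frobenius reciprocity holds:
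$$(1\wedge t)\circ\Delta_X\simeq(f\wedge1)\circ\Delta_{BS}\circ t.\tag{1}$$
The usual definition also asks that $X$ be nilpotent. We do not need this.

A saturated fusion system $\mathcal F$ on $S$ has a unique centric linking system $\mathcal L$ [Ch]. It therefore has a classifying space $B\mathcal F=|\mathcal L|^\wedge_p$ with a canonical map $f_{\mathcal F}:BS\to B\mathcal F$ [BLO].

**Miller's conjecture** (see [R, RS]). *Every retractive transfer triple comes from a $p$-local finite group: $X\simeq B\mathcal F$ under $BS$ for some saturated $\mathcal F$.*

### Previous results

Ragnarsson [R] proved the conjecture for elementary abelian $S$. He also proved the converse for every $S$: there is a retractive transfer triple $(f_{\mathcal F},t_{\mathcal F},B\mathcal F)$.

Ragnarsson and Stancu [RS] showed that Frobenius reciprocity in the double Burnside ring forces saturation. They deduced the conjecture for triples that are dominant in their sense and satisfy two further assumptions. One is that $[BP,X]\to\{BP_+,X_+\}$ is injective for all $P\le S$. The other is that $f$ preserves centric subgroups. To my knowledge this is the best previous result.

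### The new result

Call an abelian $p$-group *small* if it is elementary abelian when $p$ is odd, or has exponent at most $4$ when $p=2$.

**Theorem.** *Let $X$ be a $p$-complete space and $f:BS\to X$ a homotopy monomorphism. The following are equivalent.*

- **(a)** *$X\simeq B\mathcal F$ under $BS$, for a saturated fusion system $\mathcal F$ on $S$.*
- **(b)** *$f$ has a stable section satisfying (1).*
- **(c)** *$f$ has a stable section for which the two sides of (1) agree after precomposition with $f|_{BA}$, for every small abelian $A\le S$.*
- **(d)** *$\mathbb SX\simeq\mathbb SB\mathcal F$ under $\mathbb SBS$, for a saturated fusion system $\mathcal F$ on $S$.*

*If $p$ is odd, they are also equivalent to:*

- **(e)** *$f$ has a stable section $t$ such that $t^*(f^*x\cdot y)-x\cdot t^*y$ is nilpotent for all $x\in H^*(X)$ and $y\in H^*(BS)$.*

The implication (b)⇒(a) is Miller's conjecture. The implications from (c) and (e) strengthen it. Section 6 shows that a stable section alone does not suffice, and that elementary abelian subgroups do not suffice at $p=2$.

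### Method

Benson, Grodal and Henke [BGH] proved that small abelian subgroups control fusion. Their idea is to run a downward induction, using in each $p$-group a normal small abelian subgroup that detects $p'$-automorphisms. They use it to compare two systems already known to be saturated. In Section 3 we use it to *prove* saturation. That subgroup forces the failure of the extension axiom into a Jacobson radical, and Nakayama's lemma removes it. Under the full hypothesis (1), saturation is the part treated in [RS], and our use of fixed-point congruences follows that paper.

Section 4 recovers the unstable mapping spaces $\operatorname{Map}(BP,X)$ from stable data, one group of order $p$ at a time. This removes the two assumptions of [RS]. The shape of that induction comes from Dwyer and Zabrodsky [DZ]. The use of the Segal conjecture to study homotopy fixed points goes back to Carlsson [C2].

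In Sections 2–4, $X$ is $p$-complete, $f$ is a homotopy monomorphism with stable section $t$, and
$$\omega=tf.$$
Thus $\omega^2=\omega$ and $f\omega=f$. Also $X$ is connected, and $H^*(X)$ is of finite type.

## 2. The fusion system of a stable section

### Marks

For $p$-groups $G,H$, put $\{G,H\}=[\mathbb SBG,\mathbb SBH]$ and $\operatorname{Rep}(G,H)=\operatorname{Hom}(G,H)/\operatorname{Inn}(H)$. By the Segal conjecture [C1, LMM], $\{G,H\}$ is a free $\mathbb Z_p$-module. Its basis consists of the maps $[R,\varphi]=\varphi\circ\operatorname{tr}_R$, one for each conjugacy class of pairs $R\le G$, $\varphi:R\to H$.

For $\alpha\in\{G,H\}$ and a $p$-group $P$, define $\alpha_P:\mathbb Z_p\operatorname{Rep}(P,G)\to\mathbb Z_p\operatorname{Rep}(P,H)$ by linearity and
$$[R,\varphi]_P(\rho)=\sum_{xR\in(G/R)^{\rho(P)}}\varphi\circ c_x^{-1}\circ\rho .$$
By the double coset formula, $\alpha_P(\rho)$ is the part of $\alpha\rho\in\{P,H\}$ that involves no transfer to a proper subgroup. Write $\langle y,\sigma\rangle$ for the coefficient of $\sigma$ in $y$. We use three properties.

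- **(M1)** The assignment $\alpha\mapsto\alpha_P$ preserves composition and takes smash products to tensor products. If $\alpha_P=0$ for all $P$, then $\alpha=0$.
- **(M2)** If $q:P'\to P$ is onto, then $\alpha_{P'}(\rho q)=\alpha_P(\rho)q$.
- **(M3)** Let $P\trianglelefteq N$ be $p$-groups, let $\rho\in\operatorname{Rep}(N,G)$, and let $\sigma\in\operatorname{Rep}(P,H)$ be fixed by the conjugation action of $N$. Then
$$\langle\alpha_P(\rho|_P),\sigma\rangle\equiv\langle\alpha_N(\rho)|_P,\sigma\rangle\pmod p.$$

The first two follow from the formulas. For the last claim of (M1), consider a term $[R,\varphi]$ of $\alpha$ with $|R|$ maximal. For (M3), the cosets contributing to the left side form an $N$-set whose fixed points are the cosets contributing to the right side. Note that the restriction to $P$ of a homomorphism defined on $N$ is always $N$-fixed.

### An equivalence relation

For $\rho,\sigma\in\operatorname{Rep}(P,S)$, set
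$$g_\rho=\omega_P(\rho),\qquad m(\rho,\sigma)=\langle g_\rho,\sigma\rangle,\qquad \rho\sim\sigma\iff g_\rho=g_\sigma.$$
For a subset $D$, put $m(\rho,D)=\sum_{\sigma\in D}m(\rho,\sigma)$. A linear combination is *balanced* if its coefficients sum to zero on every $\sim$-class.

**Lemma 2.1.**

1. *The kernel of $\omega_P$ consists of the balanced elements. For a class $c$, the number $m(\rho,c)$ is $1$ if $\rho\in c$ and $0$ otherwise.*
2. *$\rho\sim\rho'$ if and only if $f\rho$ and $f\rho'$ agree as maps $\mathbb SBP\to\mathbb SX$. In particular, precomposition preserves $\sim$.*
3. *If $\rho\sim\rho'$, then $\ker\rho=\ker\rho'$.*
4. *$1-\omega$ is a $\mathbb Z_p$-linear combination of elements $[R,\varphi]-[R,\varphi']$ with $\varphi\sim\varphi'$.*

*Proof.* (1) The map $\delta=(\omega\wedge\omega)\Delta_{BS}=(t\wedge t)\Delta_Xf$ satisfies $\delta\omega=\delta$. Hence $\delta_P(g_\rho)=g_\rho\otimes g_\rho$. Composing with the map to a point shows that $g_\rho$ has coefficient sum $1$.

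Distinct nonzero group-like elements are linearly independent, so the distinct $g_\rho$ are independent over $\mathbb Q_p$. This identifies the kernel. The second assertion holds because $\rho-g_\rho$ lies in the kernel.

(2) If $f\rho=f\rho'$, then $\omega\rho=\omega\rho'$, so $\rho\sim\rho'$.

Conversely, suppose $\rho\sim\rho'$. Let $Q\trianglelefteq P$, and let $c$ be the class of $\rho|_Q$. By (M2), both $c$ and the function $m(\rho'|_Q,-)$ are $P$-invariant. Discarding the nontrivial $P$-orbits and applying (M3) gives
$$m(\rho'|_Q,c)\equiv m\big(\rho',\{\sigma:\sigma|_Q\in c\}\big)\pmod p.$$
The same congruence holds for $\rho$, with the same right side. So $m(\rho'|_Q,c)\equiv1$, and $\rho'|_Q\sim\rho|_Q$.

Every subgroup of $P$ is subnormal. Together with (M2), this shows that $\rho\lambda\sim\rho'\lambda$ for every homomorphism $\lambda$ from a $p$-group to $P$. By (M1), $\omega\rho=\omega\rho'$. Applying $f$ finishes the proof.

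(3) Suppose that $\rho'$ is nontrivial on $\ker\rho$. By (2) and (M2), the inclusion of some $C\le S$ of order $p$ is then equivalent to the trivial homomorphism. So $H^{>0}(X)\to H^*(BC)$ is zero. This is impossible, since $H^*(BC)$ is finite over $H^*(BS)$ and hence over $H^*(X)$.

(4) Left multiplication by $\omega$ kills $1-\omega$, and it kills the stated differences by (2). Subtract differences from $1-\omega$ to obtain $\alpha=\sum a_i[R_i,\varphi_i]$, where all $a_i\neq0$ and no two pairs $(R_i,\text{class of }\varphi_i)$ are $S$-conjugate.

Suppose the sum is nonempty, with $|R_1|$ maximal. The element $\alpha_{R_1}(\mathrm{incl})$ is balanced by (1). But its coefficient sum on the class of $\varphi_1$ is a positive integer multiple of $a_1$. So the sum is empty. ∎

Write $\iota_P$ for the inclusion of $P\le S$, and define
$$\operatorname{Hom}_{\mathcal F}(P,Q)=\{\varphi:P\to Q\mid\iota_Q\varphi\sim\iota_P\}.$$
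By Lemma 2.1, this is a fusion system $\mathcal F$ on $S$. Moreover, $\rho\sim\rho'$ if and only if $\rho'=\psi\rho$ for some $\psi\in\operatorname{Hom}_{\mathcal F}(\rho P,S)$.

We will need only the following consequence of reciprocity.

> **(★)** If $A$ is small abelian, $\rho\in\operatorname{Rep}(A,S)$ is injective and $\sigma\in\operatorname{Rep}(A,S)$ is not, then $m(\rho,\sigma)\equiv0\pmod p$.

**Lemma 2.2.** *A section as in (c) satisfies (★). If $p$ is odd, so does a section as in (e).*

*Proof.* Assume (c). Precompose (1) with $f\rho$ and postcompose with $t\wedge1$. This gives $(\omega\wedge\omega)\Delta\rho=(\omega\wedge1)\Delta\omega\rho$. Taking marks at $A$ gives
$$g_\rho\otimes g_\rho=\sum_\sigma m(\rho,\sigma)\,g_\sigma\otimes\sigma.$$
Thus $m(\rho,\sigma)\neq0$ implies $\sigma\sim\rho$, and Lemma 2.1(3) applies.

Assume (e), so that $A$ is elementary abelian. Transfers from proper subgroups of $A$ vanish in cohomology. Hence $(\omega\rho)^*=\sum_\sigma m(\rho,\sigma)\sigma^*$. Let $\bar\sigma$ be the composite of $\sigma^*$ with the projection onto the polynomial ring $H^*(BA)/\mathrm{nil}$. Restricting (e) along $f\rho$ gives
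$$\sum_\sigma m(\rho,\sigma)\big(\bar\sigma(f^*x)-\bar\rho(f^*x)\big)\,\bar\sigma(y)=0\qquad\text{for all }x,y.$$

By Quillen's stratification theorem [Q, §§10–11], distinct $\sigma\in\operatorname{Rep}(A,S)$ give distinct ring homomorphisms $\bar\sigma$. By Dedekind's lemma, these are linearly independent over the fraction field. So $m(\rho,\sigma)\not\equiv0$ implies $\bar\sigma f^*=\bar\rho f^*$. If such a $\sigma$ killed a subgroup $C$ of order $p$, then $H^{>0}(X)$ would have nilpotent image in $H^*(B\rho C)$. This contradicts finiteness. ∎

## 3. Small abelian subgroups force saturation

In this section all marks are reduced modulo $p$.

Let $P$ be a $p$-group. By [BGH, Theorem 2.1], which rests on work of Thompson, $P$ has a normal small abelian subgroup $A$ such that $C_{\operatorname{Aut}(P)}(A)$ is a $p$-group. Replacing $A$ by $A\cdot\Omega_1Z(P)$, we assume $\Omega_1Z(P)\le A$. A homomorphism defined on $P$ is then injective as soon as it is injective on $\alpha(A)$ for some $\alpha\in\operatorname{Aut}(P)$.

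Put $\Lambda=\mathbb F_p\operatorname{Out}(P)$, with Jacobson radical $J$. For $r\in\{S,P\}$ and $y\in\mathbb F_p\operatorname{Rep}(P,S)$, let $\bar r(y)\in\Lambda$ be the part of $r_P(y)$ supported on automorphisms.

**Lemma 3.1.** *If $y|_{\alpha(A)}=0$ for all $\alpha\in\operatorname{Aut}(P)$, then $\bar r(y)\in J$ for every $r\in\{S,P\}$.*

*Proof.* The set $O=\{\alpha|_A:\alpha\in\operatorname{Out}(P)\}\subseteq\operatorname{Rep}(A,P)$ is a transitive $\operatorname{Out}(P)$-set whose stabilizers are $p$-groups. Every simple $\Lambda$-module has a nonzero vector fixed by such a stabilizer, and so is a quotient of $\mathbb F_p[O]$. It therefore suffices to show that $\bar r(y)$ annihilates $\mathbb F_p[O]$.

Let $\mu\in O$. It is $P$-fixed, and any endomorphism of $P$ restricting to it is an automorphism. By (M2) and (M3),
$$\langle\bar r(y)\cdot\alpha|_A,\mu\rangle=\langle r_P(y\alpha)|_A,\mu\rangle=\langle r_A((y\alpha)|_A),\mu\rangle=0.\qquad∎$$

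Call an injection $\sigma:P\to S$ *self-centralizing* if $C_S(\sigma P)\le\sigma P$. Thus $\sigma P$ is $\mathcal F$-centric exactly when every member of the class of $\sigma$ is self-centralizing.

**Proposition 3.2.** *Assume (★), and let $P\le S$ be a subgroup that is not $\mathcal F$-centric. Then every $\mathcal F$-morphism $P\to S$ is a composite of restrictions of $\mathcal F$-morphisms defined on subgroups of larger order.*

*Proof.* Note that $P<S$. Let $I\subseteq\operatorname{Rep}(P,S)$ be the set of injections. Let $\approx$ be the equivalence relation on $I$ generated by $\sigma\approx\psi\sigma$, where $\sigma P<R\le S$ and $\psi\in\operatorname{Hom}_{\mathcal F}(R,S)$. It refines $\sim$. Define right $\Lambda$-modules
$$M=\mathbb F_p[I/{\approx}],\qquad K=\ker\big(M\to\mathbb F_p[I/{\sim}]\big).$$
Then $K=K'\oplus K''$, where $K''$ is supported on the injections with $\mathcal F$-centric image and $K'$ on the others. It suffices to show that $K'=0$.

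Let $\pi:\mathbb F_p\operatorname{Rep}(P,S)\to M$ send each injection to its $\approx$-class and every other homomorphism to $0$. Put $\theta=\pi\circ(1-\omega_P)$. Then
$$\theta(y)=\pi(y)\quad\text{for balanced }y.\tag{2}$$

*Step 1. There are $k_j\in K$ and $r_j\in\{S,P\}$ such that*
$$\theta(y)=\sum_jk_j\,\bar r_j(y)\quad\text{for all }y.\tag{3}$$

By Lemma 2.1(4), $1-\omega$ is a sum of terms $(\iota_Q-\psi)r$, with $Q\le S$, $\psi\in\operatorname{Hom}_{\mathcal F}(Q,S)$ and $r\in\{S,Q\}$. For $\lambda\in\operatorname{Rep}(P,Q)$, the element $\pi(\iota_Q\lambda-\psi\lambda)$ vanishes if $\lambda$ is not injective. By the definition of $\approx$, it also vanishes if $\lambda$ is injective but not onto.

So only terms with $Q\cong P$ contribute. For each of these, choose an isomorphism $\gamma:P\to Q$, and take $k_j=\pi(\iota_Q\gamma-\psi\gamma)$ and $r_j=\gamma^{-1}r$.

*Step 2. If $\tau\in I$ is not self-centralizing, then $\theta(\tau)\in KJ$.*

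Extend $\tau$ to an injection $\tilde\tau:N\to S$, where $N=P\langle z\rangle$, $z$ centralizes $P$, and $|N:P|=p$. The element $w=(1-\omega_N)(\tilde\tau)$ is balanced. Since $N$ acts trivially on $\operatorname{Rep}(P,S)$, (M3) gives $\theta(\tau)=\pi(w|_P)$.

Write $w=\sum_Lw_L$, where $w_L$ is supported on the homomorphisms with kernel $L$. Each $w_L$ is balanced by Lemma 2.1(3). We have $\pi(w_1|_P)=0$ by the definition of $\approx$. We also have $\pi(w_L|_P)=0$ if $L\cap P\ne1$.

For each remaining $L$, we have $N=P\times L$ with $|L|=p$. Then $w_L=y\circ\mathrm{pr}$ for a balanced $y\in\mathbb F_p[I]$, where $\mathrm{pr}$ is the projection with kernel $L$. By (2), $\pi(w_L|_P)=\theta(y)$. By (3) and Lemma 3.1, it is now enough to show that $y|_{A'}=0$ for each $A'=\alpha(A)$.

Let $\eta\in\operatorname{Rep}(A',S)$ be the restriction of a member of $I$. The group $B=A'\times L$ is small abelian and normal in $N$. The homomorphism $\eta\circ\mathrm{pr}:B\to S$ is $N$-fixed and not injective. Every extension of it to $N$ is injective on $A'$, hence on $P$, and so has kernel exactly $L$. Therefore (M3) and (★) give
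$$\langle y|_{A'},\eta\rangle=\langle w|_B,\eta\circ\mathrm{pr}\rangle=-m(\tilde\tau|_B,\eta\circ\mathrm{pr})=0.$$

*Step 3. If $\sigma\in I$ and $\sigma P$ is not $\mathcal F$-centric, then $\sigma\approx\tau$ for some $\tau$ that is not self-centralizing.*

Let $\varepsilon:M\to\mathbb F_p$ be $1$ on the $\approx$-classes all of whose members are self-centralizing, and $0$ on the others. Then $\varepsilon(k\lambda)=\varepsilon(k)\operatorname{aug}(\lambda)$ for $k\in M$ and $\lambda\in\Lambda$. By Step 2, $\varepsilon\theta(\tau)=0$ whenever $\tau$ is not self-centralizing.

Let $\rho$ be self-centralizing. Since $N_S(\rho P)>\rho P$, a nontrivial $p$-subgroup $U\le\operatorname{Out}(P)$ fixes $\rho$. By (M2), each $\bar r_j(\rho)$ is invariant under right multiplication by $U$, and so has augmentation $0$. By (3), $\varepsilon\theta(\rho)=0$.

Thus $\varepsilon\theta$ vanishes on $I$. By (2), $\varepsilon\pi$ is constant on each $\sim$-class. It vanishes somewhere on the class of $\sigma$, so it vanishes at $\sigma$.

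*Conclusion.* By Step 3, $K'$ is spanned by elements $\pi(\tau-\tau')$, where $\tau\sim\tau'$ and neither is self-centralizing. By (2) and Step 2, these lie in $KJ$. Projecting to $K'$ gives $K'=K'J$, so $K'=0$. ∎

**Proposition 3.3.** *If (★) holds, then $\mathcal F$ is saturated.*

*Proof.* We use the following criterion [BCGLO, Theorem 2.2; AKO, Theorem I.3.10]. A fusion system is saturated if it is generated by morphisms between centric subgroups, and every centric subgroup is conjugate to one that is fully automized and receptive. The first condition follows from Proposition 3.2 by downward induction.

Let $P$ be $\mathcal F$-centric, and let $c$ be the class of $\iota_P$. The group $\operatorname{Out}_{\mathcal F}(P)$ acts on $c$ and preserves $m(\iota_P,-)$. Since $m(\iota_P,c)=1$, some $\sigma\in c$ has $m(\iota_P,\sigma)\ne0$ and has orbit size prime to $p$.

Put $Q=\sigma P$. The orbit size is $|\operatorname{Out}_{\mathcal F}(Q):\operatorname{Out}_S(Q)|$, so $Q$ is fully automized. Also $m(\iota_Q,\iota_Q)=m(\sigma,\sigma)=m(\iota_P,\sigma)\neq0$.

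To prove that $Q$ is receptive, let $\varphi:R\to Q$ be an $\mathcal F$-isomorphism, and put
$$N=\{x\in N_S(R):\varphi c_x\varphi^{-1}\in\operatorname{Aut}_S(Q)\}.$$
Then $\varphi\in\operatorname{Rep}(R,S)$ is $N$-fixed, and $m(\iota_R,\varphi)=m(\varphi,\varphi)\ne0$. By (M3), $\varphi$ extends to a homomorphism $\tilde\varphi:N\to S$. We must find an extension that lies in $\mathcal F$.

Let $\xi:N\to S$ be any homomorphism with $\xi|_R\sim\iota_R$. Its kernel meets $R$ trivially and so centralizes $R$. As $R$ is centric, $\xi$ is injective. As $\xi R$ is centric, $\xi N$ is the full preimage in $N_S(\xi R)$ of $\xi\operatorname{Aut}_N(R)\xi^{-1}$. So $\xi N$ depends only on $\xi|_R$. Consequently, two such homomorphisms that agree on $R$ differ by an element of
$$\Gamma=\{h\in\operatorname{Aut}(N):h|_R=\mathrm{id}\}.$$

Let $D\subseteq\operatorname{Rep}(N,S)$ be the union of the classes of $\iota_Nh$ for $h\in\Gamma$. Let $D_0\subseteq\operatorname{Rep}(R,S)$ be its set of restrictions. Since $D$ is $\Gamma$-invariant, it is the full preimage of $D_0$. By (M3),
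$$m(\tilde\varphi,D)=m(\varphi,D_0)=m(\iota_R,D_0)=m(\iota_N,D)=1.$$
By Lemma 2.1(1), $\tilde\varphi\sim\iota_Nh$ for some $h\in\Gamma$. So $\tilde\varphi h^{-1}$ is an $\mathcal F$-morphism extending $\varphi$. ∎

## 4. From stable data to mapping spaces

A space is *$p$-finite* if it has finitely many components and finitely many nontrivial homotopy groups, all of them finite $p$-groups. Truncating the Bousfield–Kan tower gives a tower of $p$-finite spaces $X_n$ with
$$X\simeq\operatorname{holim}X_n,\qquad H^*(X)=\operatorname{colim}H^*(X_n);$$
see [BK, Ch. III]. For a $p$-group $P$, the spaces $\operatorname{Map}(BP,X_n)$ are again $p$-finite. Put
$$h^*(P)=\operatorname{colim}_nH^*(\operatorname{Map}(BP,X_n)).$$

**Lemma 4.1.** *Let $Y$ be the homotopy limit of a tower of connected $p$-finite spaces $Y_n$, with $h^*=\operatorname{colim}H^*(Y_n)$ of finite type. Suppose that some map $BG\to Y$, with $G$ a $p$-group, induces an injection $h^1\to H^1(BG)$. Then $h^*\cong H^*(Y)$.*

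*Proof.* We have $\pi_kY=\lim\pi_kY_n$, a pro-$p$ group, and $h^1=\operatorname{Hom}_{\rm cts}(\pi_1Y,\mathbb F_p)$. So $G$ surjects onto the Frattini quotient of $\pi_1Y$, and hence onto $\pi_1Y$. Thus $\pi_1Y$ is finite and the tower $\pi_1Y_n$ is pro-constant.

We show by induction on $k$ that $\operatorname{colim}H^*(\tau_{\le k}Y_n)\cong H^*(\tau_{\le k}Y)$, and that this is of finite type. The case $k=1$ follows from the previous paragraph. For $k\geq2$, the Serre spectral sequences give an exact sequence
$$h^k\to\operatorname{Hom}_{\rm cts}(\pi_kY,\mathbb F_p)^{\pi_1Y}\to H^{k+1}(\tau_{\le k-1}Y).$$
So the middle term is finite. An $\mathbb F_p$-representation of a finite $p$-group with finitely many fixed vectors is finite, because it embeds in the injective hull of its socle. Hence $V=\pi_kY$ is a finitely generated $\mathbb Z_p$-module, and the tower $\pi_kY_n$ is pro-isomorphic to $V/p^n$.

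By the Cartan–Serre computation, $\operatorname{colim}H^*(K(V/p^n,k))\cong H^*(K(V,k))$, and this is of finite type. Now compare the Serre spectral sequences of the fibrations $\tau_{\le k}\to\tau_{\le k-1}$. Their coefficient systems have finite filtrations with constant quotients, so the inductive hypothesis gives an isomorphism on $E_2$. This completes the induction. Letting $k$ grow proves the lemma. ∎

We use two published theorems.

**Lannes' theorem** ([L, Chs. 3–4]; see also [Mo]). Let $C$ have order $p$. Let $\operatorname{Fix}$ be the left adjoint of the functor $H^*(BC)\otimes-$, which goes from unstable modules over the Steenrod algebra to unstable $H^*(BC)$-modules. Then $\operatorname{Fix}$ is exact. If $W$ is a $C$-space whose underlying space is $p$-finite, the evaluation map $BC\times W^{hC}\to W_{hC}$ induces an isomorphism
$$\operatorname{Fix}H_C^*(W)\cong H^*(W^{hC}).$$
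By adjunction, $H^*(W^{hC})$ is then generated over the Steenrod algebra by the Künneth components of the pullbacks of classes in $H^*_C(W)$.

**The Segal conjecture** ([C1, LMM]; see also [MSZ]). For a spectrum $Y$, let $b_PY=F(EP_+,Y)$ be the cofree genuine $P$-spectrum on $Y$ with trivial action. For any space $Z$, Borel completion gives a natural map of genuine $P$-spectra
$$\Sigma^\infty_+\operatorname{Map}(EP,Z)\longrightarrow b_P\mathbb SZ.\tag{4}$$
For $Z=BS$, the $P$-space $\operatorname{Map}(EP,Z)$ is the classifying space for $P$-equivariant principal $S$-bundles. The theorem says that in this case (4) is an equivalence mod $p$.

Put $\Phi_PY=(\Phi^Pb_PY)^\wedge_p$, where $\Phi^P$ denotes geometric fixed points. Applying $\Phi^P$ to (4) gives a natural map
$$\chi_P:\mathbb S\operatorname{Map}(BP,Z)\longrightarrow\Phi_P\mathbb SZ,$$
which is an equivalence for $Z=BS$. Its target is functorial in *stable* maps, so $t$ can be applied to it.

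**Proposition 4.2.** *Assume that $\mathcal F$ is saturated. For every $p$-group $P$:*

1. *$h^*(P)\to H^*(\operatorname{Map}(BP,X))$ is an isomorphism;*
2. *$\chi_P:\mathbb S\operatorname{Map}(BP,X)\to\Phi_P\mathbb SX$ is an equivalence;*
3. *$\operatorname{Rep}(P,S)/{\sim}\to[BP,X]$ is a bijection.*

*Proof.* We use induction on $|P|$. The case $P=1$ is clear. Otherwise choose $Q\trianglelefteq P$ of index $p$, and put $C=P/Q$ and $E=\Phi_P\mathbb SX$.

By naturality and the Segal conjecture, the composite
$$\mathbb S\operatorname{Map}(BP,BS)\to\mathbb S\operatorname{Map}(BP,X)\xrightarrow{\chi_P}E\tag{5}$$
is identified with $\Phi_Pf$. It therefore has the section $\Phi_Pt$. In particular, $E$ is connective and $\chi_P^*$ is injective.

For a space $Z$, put $W_Z=\operatorname{Map}(EP/Q,Z)$ and $G_Z=\Phi^Qb_P\mathbb SZ$. The $C$-space $W_Z$ has underlying space $\operatorname{Map}(BQ,Z)$, and
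$$W_Z^{hC}\simeq W_Z^C=\operatorname{Map}(BP,Z).$$
Applying $\Phi^Q$ to (4) gives a map of genuine $C$-spectra $\Sigma^\infty_+W_Z\to G_Z$. Up to completion, its underlying map is $\chi_Q$, and its map on geometric $C$-fixed points is $\chi_P$. So it induces an isomorphism on Borel cohomology $H^*_C$ for $Z=BS$ and, by induction, for $Z=X$.

*Step 1. The map $h^*(P)\to H^*(\operatorname{Map}(BP,BS))$ is injective.*

The map $G_{BS}\to G_X$ has an equivariant section induced by $t$. Hence $H^*_C(W_X)\to H^*_C(W_{BS})$ is injective. Assertion 1 for $Q$ and the Serre spectral sequence give $H^*_C(W_X)=\operatorname{colim}H^*_C(W_{X_n})$. The functor $\operatorname{Fix}$ is exact and preserves colimits, so
$$h^*(P)=\operatorname{Fix}H^*_C(W_X)\hookrightarrow\operatorname{Fix}H^*_C(W_{BS})=H^*(\operatorname{Map}(BP,BS)).$$
In particular, $h^*(P)$ is of finite type.

*Step 2. The image of $h^*(P)$ in $H^*(\operatorname{Map}(BP,X))$ lies in the image of $\chi_P^*$.*

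Let $u\in H^k_C(W_X)$. By Lannes' theorem, it suffices to treat the Künneth components of the restriction of $u$ to $BC\times W_X^C$.

Since $H^k_C(W_X)=H^k_C(G_X)$, the class $u$ extends to a map of genuine $C$-spectra $G_X\to\Sigma^kb_CH\mathbb F_p$. Taking geometric fixed points gives a map $E\to\Sigma^kH\mathbb F_p^{tC}$. Its composite with $\chi_P$ is
$$\mathbb SW_X^C\longrightarrow\Sigma^kH\mathbb F_p^{hC}\simeq\prod_{i\ge0}\Sigma^{k-i}H\mathbb F_p\longrightarrow\Sigma^kH\mathbb F_p^{tC}.$$
The coordinates of the first arrow are exactly the Künneth components in question. The last arrow is the canonical map. It is a map of $H\mathbb F_p$-modules that is injective on homotopy groups, so it has a retraction. Thus every component factors through $\chi_P$.

*Step 3. Each component is detected by a single centralizer.*

For a map $a:Z\times BP\to X$, consider the composite $\mathbb SZ\to\mathbb S\operatorname{Map}(BP,X)\to E$ given by the adjoint of $a$. It depends only on the stable class of $a$, because by naturality it equals
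$$\mathbb SZ\to\mathbb S\operatorname{Map}(BP,Z\times BP)\xrightarrow{\chi_P}\Phi_P\mathbb S(Z\times BP)\xrightarrow{\Phi_Pa}E.$$

Recall that $\operatorname{Map}(BP,BS)\simeq\coprod_{\rho}BC_S(\rho P)$, with $\rho$ running over $\operatorname{Rep}(P,S)$. For $x\in H^*(E)$, write $x_\rho$ for its pullback along (5) to $BC_S(\rho P)$.

In a given $\sim$-class, choose $\sigma$ with $\sigma P$ fully centralized. For each $\rho\sim\sigma$, saturation provides an $\mathcal F$-morphism $\psi$ defined on $\rho P\cdot C_S(\rho P)$ with $\psi\rho=\sigma$. The two homomorphisms
$$C_S(\rho P)\times P\to S,\qquad(z,v)\mapsto z\rho(v),\qquad(z,v)\mapsto\psi(z)\sigma(v)$$
are equivalent under $\sim$. By Lemma 2.1(2), their composites with $f$ agree stably. Therefore
$$x_\rho=\psi^*(x_\sigma).\tag{6}$$
By Step 2, (6) also holds for the pullbacks of every $x\in h^*(P)$.

*Conclusion.* The set $[BP,X]=\lim[BP,X_n]$ is profinite, and $h^0(P)$ is its ring of locally constant functions. By Step 1, this set is finite and $\operatorname{Rep}(P,S)$ maps onto it. By (6) in degree zero, equivalent homomorphisms have the same image. The converse holds by Lemma 2.1(2). This proves assertion 3.

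The ring $h^*(P)$ is now a finite product, with one factor for each component of $\operatorname{Map}(BP,X)$. By Step 1 and (6), the factor belonging to the class of $\sigma$ injects into $H^*(BC_S(\sigma P))$. Lemma 4.1, applied to each component, proves assertion 1.

By Step 2 and assertion 1, $\chi_P^*$ is surjective. It is injective by (5). So $\chi_P$ is a mod $p$ cohomology equivalence between connective $p$-complete spectra, and hence an equivalence. ∎

## 5. Proof of the Theorem

Ragnarsson's theorem [R] gives (a)⇒(b). The implications (b)⇒(c), (b)⇒(e) and (a)⇒(d) are immediate.

By Lemma 2.2, condition (c) gives a section satisfying (★), and so does (e) when $p$ is odd. If (d) holds, transporting $t_{\mathcal F}$ along the equivalence gives a section with $\omega=t_{\mathcal F}f_{\mathcal F}$, which again satisfies (★). It remains to show that (★) implies (a).

Assume (★), and let $\mathcal F$ be the fusion system of Section 2. It is saturated by Proposition 3.3. We use the following results of [BLO], where $\mathcal O(\mathcal F^c)$ is the orbit category of centric subgroups.

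- **(B1)** $[BP,B\mathcal F]$ is $\operatorname{Rep}(P,S)$ modulo $\mathcal F$-conjugacy. For $\mathcal F$-centric $P$, the natural map $BZ(P)\to\operatorname{Map}(BP,B\mathcal F)_{f_{\mathcal F}\iota_P}$ is an equivalence (Theorem 4.4).
- **(B2)** For any centric linking system $\mathcal L$ of $\mathcal F$, restriction identifies $H^*(|\mathcal L|)=H^*(|\mathcal L|^\wedge_p)$ with the ring of $\mathcal F$-stable elements in $H^*(BS)$ (Theorem 5.8).
- **(B3)** If a functor from $\mathcal O(\mathcal F^c)$ to spaces lifts the homotopy functor $P\mapsto BP$, its homotopy colimit is equivalent under $BS$ to the nerve of a centric linking system of $\mathcal F$ (Propositions 2.2 and 2.3).

**The stable type of $X$.** Sections 2–4 also apply to the triple $(f_{\mathcal F},t_{\mathcal F},B\mathcal F)$. By Proposition 4.2(3) and (B1), its relation $\sim$ is $\mathcal F$-conjugacy, just as for $X$. Lemma 2.1(2) and (4), applied to both triples, give
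$$f_{\mathcal F}(1-tf)=0,\qquad f(1-t_{\mathcal F}f_{\mathcal F})=0.$$
So $u=f_{\mathcal F}t$ and $v=ft_{\mathcal F}$ satisfy $uf=f_{\mathcal F}$ and $vf_{\mathcal F}=f$. Since $f$ and $f_{\mathcal F}$ have stable sections, $u$ and $v$ are inverse equivalences under $\mathbb SBS$.

**Centric subgroups.** Apply $\Phi_P$ to $u$, and use Proposition 4.2(2) for both spaces. It follows that $H^*(\operatorname{Map}(BP,X))$ and $H^*(\operatorname{Map}(BP,B\mathcal F))$ embed in $H^*(\operatorname{Map}(BP,BS))$ with the same image. For $P=1$, this identifies $H^*(X)$ with the $\mathcal F$-stable elements.

For $\mathcal F$-centric $P$, the same comparison and (B1) show that
$$BZ(P)\longrightarrow\operatorname{Map}(BP,X)_{f\iota_P}\tag{7}$$
is a mod $p$ cohomology equivalence. Both spaces are homotopy limits of $p$-finite spaces, and so are local for mod $p$ homology. Hence (7) is an equivalence.

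**The comparison map.** In the $\infty$-category of spaces over $X$, take the full subcategory on the objects $f\iota_P:BP\to X$ with $P$ $\mathcal F$-centric. The space of morphisms from $P$ to $Q$ is the homotopy fibre of
$$\operatorname{Map}(BP,BQ)\longrightarrow\operatorname{Map}(BP,X)$$
over $f\iota_P$.

By Proposition 4.2(3), the components that map to the component of $f\iota_P$ are indexed by $\operatorname{Hom}_{\mathcal F}(P,Q)/\operatorname{Inn}(Q)$. Each is equivalent to $BZ(P)$, since $P$ is centric. Each maps by an equivalence, by (7). So the morphism spaces are homotopy discrete, and the subcategory is equivalent to $\mathcal O(\mathcal F^c)$.

Its forgetful functor to spaces lifts $P\mapsto BP$, and the homotopy colimit of this functor maps to $X$. By (B3), we obtain a centric linking system $\mathcal L$ and a map $|\mathcal L|\to X$ extending $f$. By (B2), both cohomology rings are the $\mathcal F$-stable elements of $H^*(BS)$. So this map is a mod $p$ equivalence. As $X$ is $p$-complete, $B\mathcal F=|\mathcal L|^\wedge_p\simeq X$ under $BS$. ∎

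## 6. The limits of the hypotheses

For $p$ odd, let $Q=C_p$ and let $\alpha$ be inversion. For $p=2$, let $Q=Q_8$ and let $\alpha$ be an automorphism of order $3$. Put $G=Q\rtimes\langle\alpha\rangle$ and $S=Q\times C_p$, with inclusion $i:Q\to S$ and projection $q:S\to Q$. The homotopy pushout $BS\cup_{BQ}BG^\wedge_p$ has finite fundamental group, so it is $p$-good. Let $X$ be its $p$-completion, and let $f:BS\to X$ be the natural map.

Let $e\in\{Q,Q\}$ be the average of the powers of $\alpha$. This idempotent splits off $\mathbb SBG$. The retraction $q$ gives splittings $\mathbb SBS\simeq\mathbb SBQ\vee Z$ and $\mathbb SX\simeq\mathbb SBG\vee Z$. So $f$ has a stable section with
$$\omega=1-i(1-e)q.$$
Moreover, $H^*(X)=\{y\in H^*(BS):i^*y\in H^*(BG)\}$. This ring contains $H^*(B(G\times C_p))$, so $f$ is a homotopy monomorphism.

Suppose that $X\simeq B\mathcal F$ under $BS$. Then $\alpha\in\operatorname{Aut}_{\mathcal F}(Q)$. The subgroup $Q$ is fully centralized and $QC_S(Q)=S$, so $\alpha$ extends to some $\beta\in\operatorname{Aut}_{\mathcal F}(S)$.

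The map $\beta^*$ fixes $H^*(X)$ pointwise. This ring contains the ideal $\ker i^*$, which contains a non-zero-divisor $z$ inflated from $C_p$. Then $z\,\beta^*y=\beta^*(zy)=zy$ for all $y$, so $\beta^*=1$. But $\alpha$ acts nontrivially on $H^1(BQ)$, a contradiction. Thus **a stable section alone does not suffice, at any prime.**

Now let $p=2$. For the inclusion $\rho$ of an elementary abelian subgroup of $S$, the map $q\rho$ has image in $Z(Q_8)$, so $\omega\rho=\rho$. Hence (1) holds after precomposition with $f\rho$. Also $\omega^*y-y$ vanishes on all elementary abelian subgroups, and so is nilpotent by [Q]. This gives the condition in (e). Thus **at $p=2$, exponent $4$ cannot be replaced by exponent $2$ in (c), and (e) does not imply (a).**
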